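\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\def\D{\Delta}
\def\g{\gamma}
\def\l{\lambda}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\B{\mathcal B}
\def\K{\mathcal K}
\def\PP{\mathcal P}
\def\M{\widetilde M}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\cd}{cd}

\begin{document}
\title{Entropy rigidity without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An arbitrary Riemannian metric on a closed aspherical manifold with acylindrically hyperbolic fundamental group is locally symmetric as soon as its linear drift equals its volume entropy, or one of four related equalities holds. We also show that every closed harmonic manifold is locally symmetric.
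\end{abstract}
\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$, with universal cover $\M$ and fundamental group $G$. We write $\D=\Div\nabla$ for the Laplacian of $\M$, $p(t,x,y)$ for the kernel of $e^{t\D}$ and $dx$ for the Riemannian measure. The bottom of the spectrum, the linear drift, the stochastic entropy and the volume entropy are
\begin{align*}
\l_0&=\inf_{f\in C_c^2(\M)}\frac{\int|\nabla f|^2}{\int f^2}, &
\ell&=\lim_{t\to\infty}\frac1t\int d(x,y)\,p(t,x,y)\,dy,\\
h&=\lim_{t\to\infty}-\frac1t\int p(t,x,y)\ln p(t,x,y)\,dy, &
v&=\lim_{t\to\infty}\frac1t\ln\Vol B(x,t).
\end{align*}
By \cite{L1}, \cite{Gu} and \cite{L2}, they always satisfy
\begin{equation}\label{ineq}
4\l_0\le h\le\ell v\le v^2\qquad\text{and}\qquad\ell^2\le h.
\end{equation}
We study the five equalities
\begin{equation}\label{eq}
\ell=v,\qquad h=v^2,\qquad 4\l_0=v^2,\qquad \ell^2=h,\qquad 4\l_0=h.
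\end{equation}
All of them hold on symmetric spaces of nonpositive curvature, and by \eqref{ineq} each of the first three implies the fourth. Ledrappier \cite{L3} proved that $\ell^2=h$ characterizes symmetric spaces when $M$ has nonpositive curvature. Rank rigidity reduces his theorem to manifolds of rank one, whose fundamental groups are acylindrically hyperbolic (see \cite{Os}). We show that in this case the hypothesis on the metric can be dropped altogether.

\begin{theo}\label{main}
Assume that $M$ is aspherical and that $G$ is acylindrically hyperbolic. Then each of the equalities \eqref{eq} holds if, and only if, $M$ is locally symmetric of negative curvature.
\end{theo}

The theorem applies to every metric on a manifold homotopy equivalent to a closed rank one manifold of nonpositive curvature. It also applies to every metric on a closed aspherical manifold whose group is hyperbolic, or hyperbolic relative to proper subgroups. It follows from a statement in which asphericity is not assumed. Let $\cd_\Q$ denote rational cohomological dimension.

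\begin{theo}\label{general}
Assume that $G$ is acylindrically hyperbolic and that one of the equalities \eqref{eq} holds. Then $G$ is word hyperbolic, and either $M$ is locally symmetric of negative curvature or $\cd_\Q G<n$.
\end{theo}

In particular, ``aspherical'' can be replaced by ``rationally essential'' in Theorem \ref{main}.

The closest earlier results are those of Ledrappier and Shu \cite{LSh}, who extended \cite{L3} to manifolds without focal points, and of Zimmer \cite{Z}, who treated $4\l_0=v^2$ for visibility manifolds without conjugate points. Ledrappier and Wang \cite{LW} obtained rigidity under a sharp lower bound on the Ricci curvature. In Theorem \ref{main}, the absence of conjugate points and the Gromov hyperbolicity of $\M$ are conclusions. The case of $4\l_0=h$ was left open in \cite{L3} and \cite{LSh}, outside of negative curvature. It is settled by the following general fact, combined with \cite[Theorem 1.1]{LSh}.

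\begin{theo}\label{equiv}
For every closed manifold $M$, the equalities $4\l_0=h$ and $\ell^2=h$ are equivalent. In particular, if $M$ has no focal points, then $4\l_0=h$ if, and only if, $M$ is locally symmetric.
\end{theo}

There is one class of manifolds for which we can dispense with the hypothesis on $G$ as well. A complete manifold is \emph{harmonic} if its volume density in normal coordinates depends only on the radius. Closed harmonic manifolds with infinite fundamental group satisfy all the equalities \eqref{eq}. The Lichnerowicz conjecture predicts that closed harmonic manifolds are locally symmetric. It was proved by Szab\'o \cite{Sz} when $G$ is finite, and by Knieper \cite{Kn} when there are no focal points, when $G$ is hyperbolic, or when the volume growth is purely exponential. Without a compact quotient it is false \cite{DR}.

\begin{theo}\label{harm}
A simply connected noncompact harmonic manifold is either flat or of purely exponential volume growth. Consequently, every closed harmonic manifold is flat or locally symmetric of rank one.
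\end{theo}

Neither hypothesis of Theorem \ref{main} can simply be deleted. Let $\Sigma$ be a closed hyperbolic surface. The equalities \eqref{eq} hold on $\Sigma\times F$ for every closed simply connected Riemannian manifold $F$. They also hold on the unit tangent bundle of $\Sigma$ with the Sasaki metric, which is aspherical and not locally symmetric. These examples suggest that $\ell^2=h>0$ always forces a Riemannian submersion with minimal fibres from $\M$ onto a symmetric space of noncompact type. We do not prove this. In particular, we do not treat arbitrary metrics on products or on locally symmetric spaces of higher rank, and we do not describe the metric in the second alternative of Theorem \ref{general}.

In section 2 we show that, in the equality case and after rescaling, the Poisson kernels are of the form $e^{-b}$ with $|\nabla b|=\D b=1$. This proves Theorem \ref{equiv} and reduces Theorem \ref{general} to two propositions. Section 3 uses acylindricity to show that the product of two typical Poisson kernels has the same finite integral on all level sets of one of them. Section 4 deduces from this identity that $\M$ is Gromov hyperbolic. Section 5 contains the proof of Theorem \ref{harm} and is independent of the others.

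\section{Generalities and reduction of Theorem \ref{main}}

We fix a point $o\in\M$ and a bounded Borel fundamental domain $M_0$ for $G$.

\subsection{Harmonic measures}

Let $\K$ be the set of positive harmonic functions $k$ on $\M$ with $k(o)=1$. It is compact in the $C^\infty$ topology, and $G$ acts on it by $gk=k\circ g^{-1}/k(g^{-1}o)$. Each element of $\K$ is the barycenter of a unique probability measure carried by the minimal elements of $\K$. Let $\nu$ be the measure representing the constant $1$, and put $d\nu_x(k)=k(x)\,d\nu(k)$. Then $g_*\nu_x=\nu_{gx}$, and $(\K,\nu)$ is the Poisson boundary of $\M$.

Let $Z$ be a compact metrizable $G$-space. By Garnett \cite{Ga} (see also \cite[Section 2]{L2}), the lamination $G\backslash(\M\times Z)$ carries harmonic probability measures. Such a measure $m'$ lifts to a $G$-invariant measure $k_z(x)\,dx\,d\rho(z)/\Vol M$, where $\rho$ is a probability measure on $Z$, $k_z\in\K$ and $\int k_z\,d\rho=1$. Let $W(x,z)$ be a measurable $G$-invariant vector field tangent to $\M$, bounded together with its first derivatives in $x$. Integration by parts with an invariant partition of unity gives
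\begin{equation}\label{green}
\int\Div W\,dm'=-\int\langle W,\nabla\ln k_z\rangle\,dm'.
\end{equation}
We denote by $m$ the harmonic measure obtained from $Z=\K$ and $\rho=\nu$. Kaimanovich's formula \cite{K1} reads $h=\int|\nabla\ln k|^2\,dm$. The next lemma is a form of his entropy criterion.

\begin{lem}\label{jensen}
Every harmonic measure $m'$ satisfies $\int|\nabla\ln k_z|^2\,dm'\le h$. In case of equality, the image of $\rho$ under $z\mapsto k_z$ is $\nu$.
\end{lem}

\begin{proof}
Let $\theta_z$ be the measure representing $k_z$. By uniqueness, $\int\theta_z\,d\rho=\nu$. The Cauchy--Schwarz inequality gives, at every point $x$,
$$\frac{|\nabla k_z|^2}{k_z}\le\int\frac{|\nabla k|^2}{k}\,d\theta_z(k),$$
with equality only if $\nabla\ln k(x)=\nabla\ln k_z(x)$ for $\theta_z$-almost every $k$. Integrating in $z$ and over $x\in M_0$ proves the inequality. The same computation can be made on each $gM_0$. So equality forces $\theta_z$ to be the Dirac mass at $k_z$, for almost every $z$.
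\end{proof}

\subsection{The equality case}

If $h=0$, then $\ell=\l_0=0$ by \eqref{ineq}. Theorem \ref{equiv} is therefore contained in the following proposition.

\begin{prop}\label{kernel}
If $h>0$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\ell^2=h$;
\item[(ii)] $4\l_0=h$;
\item[(iii)] $|\nabla\ln k|^2\equiv h$ for every $k$ in the support of $\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{jensen} and continuity, (iii) holds as soon as some harmonic measure $m'$ satisfies $|\nabla\ln k_z|^2=h$ almost everywhere.

Assume (i). In \cite[Section 3]{L2}, a harmonic measure is constructed with $Z$ the Busemann compactification of $\M$, such that $\ln k_z=-\ell z$ almost everywhere and $\int|\nabla\ln k_z|^2\,dm'=h$. The functions $z$ are $1$-Lipschitz, so $|\nabla\ln k_z|^2\le\ell^2=h$. Equality must then hold almost everywhere.

Assume (ii). Take for $Z$ the compact set of positive solutions of $\D\psi=-\l_0\psi$ with $\psi(o)=1$, which is not empty \cite{Su}. Let $m'$ be any harmonic measure. The field $W=\nabla\ln\psi$ satisfies $\Div W=-\l_0-|W|^2$, so \eqref{green} gives
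$$\l_0=\frac14\int|\nabla\ln k_\psi|^2\,dm'-\int\Big|W-\frac12\nabla\ln k_\psi\Big|^2dm'.$$
The first term is at most $h/4=\l_0$. Hence $k_\psi=\psi^2$ for almost every $\psi$. Then $0=\D(\psi^2)=2\psi^2(|W|^2-\l_0)$, and $|\nabla\ln k_\psi|^2=4\l_0=h$.

Assume (iii), and let $b=-\ln k/\sqrt h$ for some $k$ in the support of $\nu$. Then $|\nabla b|=1$ and $\D b=\sqrt h$. It follows that $\int(b(y)-b(x))\,p(t,x,y)\,dy=t\sqrt h$, so $\ell\ge\sqrt h$. For $f\in C_c^2(\M)$,
$$\sqrt h\int f^2=-2\int f\langle\nabla f,\nabla b\rangle\le2\|f\|_2\|\nabla f\|_2,$$
so $4\l_0\ge h$. The opposite inequalities are in \eqref{ineq}.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{general}}\label{reduction}

A closed aspherical $n$-manifold has $\cd_\Q G=n$, so it suffices to prove Theorem \ref{general}. We make its assumptions from here to the end of section 4. The group $G$ is not amenable, so $\l_0>0$ by \cite{Br}, and $h>0$. We rescale the metric so that $h=1$.

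Let $\B$ be the compact set of functions $-\ln k$, for $k$ in the support of $\nu$. We regard $\nu$ as a measure on $\B$. By Proposition \ref{kernel}, every $b\in\B$ satisfies
$$|\nabla b|=1,\qquad\D b=1,\qquad\frac{d\nu_x}{d\nu}(b)=e^{-b(x)}.$$
Since $\B$ and $M$ are compact, the derivatives of $b$ of each positive order are bounded on $\M$, uniformly in $b$. We denote by $\phi_t=\phi_t^b$ the flow of $-\nabla b$. It satisfies $b\circ\phi_t=b-t$ and multiplies volumes by $e^{-t}$. Its orbits are globally minimizing geodesics, because $b$ is $1$-Lipschitz.

The two main steps are the following.

\begin{prop}\label{mass}
For $\nu\otimes\nu$-almost every $(b,b')$ there is a number $\Phi=\Phi(b,b')\in(0,\infty)$ such that, for every Borel function $f\ge0$ on $\R$,
$$\int_{\M}f(b)\,e^{-b-b'}\,dx=\Phi\int_\R f.$$
\end{prop}

\begin{prop}\label{hyp}
The manifold $\M$ is Gromov hyperbolic.
\end{prop}

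We combine them with two known results. The second one rests on \cite{FL}, \cite{BFL} and \cite{BCG}.

\begin{prop}[Ancona {\cite[Chapter V]{A}}]\label{ancona}
If $\M$ is Gromov hyperbolic and $\l_0>0$, there is an equivariant homeomorphism $\xi\mapsto k_\xi$ from the Gromov boundary $\partial\M$ onto the set of minimal elements of $\K$. The function $k_\xi$ is bounded outside each neighbourhood of $\xi$ in $\M\cup\partial\M$.
\end{prop}

\begin{prop}[Zimmer {\cite[Theorem 1]{Z}}]\label{zimmer}
Assume that $\M$ is Gromov hyperbolic and has no conjugate points, and that all its Busemann functions are $C^2$ with the same constant Laplacian. Then $M$ is flat or locally symmetric of negative curvature.
\end{prop}

By Proposition \ref{hyp}, $G$ is a non-elementary hyperbolic group, so it acts minimally on $\partial\M=\partial G$. The support of $\nu$ is closed and invariant. Hence $\B$ consists of all the functions $b_\xi=-\ln k_\xi$, $\xi\in\partial\M$. The function $k_\xi$ tends to infinity along the geodesic ray issued from $-\nabla b_\xi(x)$, so this ray converges to $\xi$. For each $x$, we thus get a continuous injection into the unit tangent sphere:
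$$\iota_x:\partial G\to S_x\M,\qquad\iota_x(\xi)=-\nabla b_\xi(x).$$

Suppose that $\iota_x$ is not onto for some $x$. Then $\partial G$ is a proper closed subset of an $(n-1)$-sphere, and its rational \v Cech cohomology vanishes in degrees $j\ge n-1$. By Bestvina and Mess \cite{BM}, the reduced group $\check H^j(\partial G;\Q)$ is isomorphic to $H^{j+1}(G;\Q G)$. A hyperbolic group is of type FP over $\Q$, so $\cd_\Q G$ is the largest $j$ with $H^j(G;\Q G)\ne0$. Therefore $\cd_\Q G<n$.

Suppose now that every $\iota_x$ is onto. Then every geodesic is globally minimizing, and there are no conjugate points. Let $\g$ be a geodesic ray, $\xi$ its endpoint, and $B=\lim_t\,(d(\cdot,\g(t))-t)$ its Busemann function. For $y\in\M$, the segments from $y$ to $\g(t)$ subconverge to a ray along which $B$ decreases with unit speed. By hyperbolicity this ray ends at $\xi$. Its initial vector is $\iota_y(\eta)$ for some $\eta$, and necessarily $\eta=\xi$. Hence $\nabla B=\nabla b_\xi$ wherever the Lipschitz function $B$ is differentiable, and $B-b_\xi$ is constant. So $B$ is smooth and $\D B=1$. Proposition \ref{zimmer} applies, and $M$ is not flat since $h>0$. This proves Theorem \ref{general}.

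\section{Proof of Proposition \ref{mass}}

For $\zeta=(b,b')\in\B\times\B$, we put $\mu_\zeta=e^{-b-b'}dx$. The measure
$$d\mu_\zeta(x)\,d\nu(b)\,d\nu(b')=d\nu_x(b)\,d\nu_x(b')\,dx$$
on $\M\times\B\times\B$ is $G$-invariant. We denote it by $\widetilde\mu$. It induces a finite measure $\mu$ on $\Omega=G\backslash(\M\times\B\times\B)$.

\subsection{Slabs of finite mass}

By \cite[Theorem 1.2]{Os}, $G$ has a Cayley graph $Y$, for a possibly infinite generating set, which is hyperbolic and on which the action is non-elementary and acylindrical. The last word means that for each $\varepsilon$ there are $L,N$ such that, given two points at distance at least $L$, at most $N$ elements of $G$ move both by at most $\varepsilon$.

The space $(\B,\nu)$ is the Poisson boundary of a random walk on $G$ whose step distribution has full support (\cite{LS}, \cite{K2}). By \cite[Theorem 1.1]{MT}, this walk converges almost surely in $\partial Y$, and its hitting measure has no atoms. We obtain an equivariant measurable map from an invariant conull subset of $\B$ to $\partial Y$. It sends almost every pair $\zeta$ to a pair of distinct points $\xi,\xi'$.

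In terms of Gromov products in $Y$, define for $g,g'\in G$
$$\tau_\zeta(g,g')=(\xi|g')_g-(\xi'|g')_g,\qquad A(\zeta)=\{g\in G:(\xi|\xi')_g\le C_0\}.$$
Here $C_0$ is a constant, so large that $A(\zeta)$ always contains a quasi-geodesic from $\xi$ to $\xi'$. Both objects are equivariant. In a tree, $\tau_\zeta$ is the signed distance between the projections to the geodesic $(\xi,\xi')$. In general, tree approximation gives a constant $C$, depending only on $Y$, such that
\begin{equation}\label{tau}
\begin{gathered}
|\tau_\zeta(g,g')|\le d_Y(g,g'),\qquad
|\tau_\zeta(g,g'')-\tau_\zeta(g,g')-\tau_\zeta(g',g'')|\le C,\\
d_Y(g,g')\le|\tau_\zeta(g,g')|+C\quad\text{if }g,g'\in A(\zeta).
\end{gathered}
\end{equation}
For $x\in\M$, let $[x]$ be the element of $G$ such that $x\in[x]M_0$. Put $\tau(x)=\tau_\zeta(e,[x])$ and $\Sigma_r=\{x:|\tau(x)|\le r\}$.

\begin{lem}\label{slab}
For almost every $\zeta$, we have $\mu_\zeta(\Sigma_r)<\infty$ for all $r$.
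\end{lem}

\begin{proof}
We apply mass transport to the strips of Maher and Tiozzo \cite{MT}. Let $L,N$ be the acylindricity constants for $\varepsilon=5C+1$. For $w\in G$ with $d_Y(e,w)\ge L$, set
$$S_w(\zeta)=\{g\in G:\ g\in A(\zeta)\text{ and }gw\in A(\zeta)\}.$$
Suppose that $g,g'\in S_w(\zeta)$, that $|\tau_\zeta(e,g)-\tau_\zeta(e,g')|\le1$, and that $\tau_\zeta(g,gw)$ and $\tau_\zeta(g',g'w)$ have the same sign. By \eqref{tau}, the last two numbers differ by at most $C$. Again by \eqref{tau}, we get $|\tau_\zeta(g,g')|\le C+1$ and $|\tau_\zeta(gw,g'w)|\le4C+1$. So $g'g^{-1}$ moves both $g$ and $gw$ by at most $\varepsilon$, which leaves at most $N$ choices for $g'$ once $g$ is given. Hence, for each positive integer $r$,
$$\#\{g\in S_w(\zeta):|\tau_\zeta(e,g)|\le r\}\le4rN.$$
Cutting $\M$ into the sets $g^{-1}M_0$ and using the invariance of $\widetilde\mu$, we find
\begin{multline*}
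\widetilde\mu\{(x,\zeta):e\in S_w(\zeta),\ |\tau_\zeta([x],e)|\le r\}\\
=\sum_{g\in G}\widetilde\mu\{(x,\zeta):x\in M_0,\ g\in S_w(\zeta),\ |\tau_\zeta(e,g)|\le r\}\le4rN\Vol M.
\end{multline*}
The conclusion therefore holds for almost every $\zeta$ such that $e\in S_w(\zeta)$. By \eqref{tau}, the conclusion is a $G$-invariant property of $\zeta$. So it holds for almost every $\zeta$ such that $S_w(\zeta)\ne\emptyset$. Since $A(\zeta)$ is unbounded, almost every $\zeta$ has this property for one of the countably many $w$.
\end{proof}

\subsection{Finiteness of the flux}

Consider the vector field $V=\nabla b-\nabla b'$ and its flow $\sigma_t$. We have
$$|V|\le2,\qquad\langle V,\nabla b\rangle=\tfrac12|V|^2,\qquad\Div(e^{-b-b'}V)=0.$$
Thus $\sigma_t$ preserves $\mu_\zeta$, and it induces a flow on $\Omega$ which preserves $\mu$.

By Poincar\'e recurrence, at $\mu$-almost every point where $V\ne0$, the integral of $|V|^2$ diverges along both half-orbits. Along such an orbit, $b$ increases strictly from $-\infty$ to $+\infty$. Let $H$ be the set of points of $\{b=0\}$ which lie on such orbits. For almost every $\zeta$, the map $(y,t)\mapsto\sigma_ty$ identifies $H\times\R$ with a conull subset of $\{V\ne0\}$. In these coordinates the invariant measure $\mu_\zeta$ takes the form $\varphi\otimes dt$, for some measure $\varphi$ on $H$. Put $\Phi=\varphi(H)$. Integrating along the orbits, we get, for all Borel $f\ge0$,
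\begin{equation}\label{flux}
\int_{\M}f(b)\,\tfrac12|V|^2\,d\mu_\zeta=\Phi\int_\R f.
\end{equation}

\begin{lem}\label{finite}
For almost every $\zeta$, the number $\Phi$ is finite.
\end{lem}

\begin{proof}
By \eqref{tau}, there is a constant $C'$ such that $|\tau(x)-\tau(y)|\le C'$ whenever $d(x,y)\le2$. So $\tau$ varies by at most $C'$ on a piece of orbit of duration one. By Lemma \ref{slab}, $\varphi$-almost every orbit spends a finite time in each $\Sigma_r$. Hence $\tau(\sigma_ty)$ has a limit in $\{-\infty,+\infty\}$ as $t\to+\infty$, and also as $t\to-\infty$.

We claim that the two limits differ almost everywhere. Let $E\subset\Omega$ be the invariant set where both are $+\infty$. Let $E_0$ be the set of points of $E$ such that
$$\tau_\zeta([x],[\sigma_jx])\ge-C-1\quad\text{for all }j\in\mathbb Z.$$
Consider an orbit of $\sigma_1$ in $E$, and let $\tau_0$ be the minimum of $\tau$ on a lift of it. By \eqref{tau}, the orbit is in $E_0$ when $\tau=\tau_0$, and it is not in $E_0$ when $\tau>\tau_0+2C+1$. So it visits $E_0$ at least once, and only finitely many times. Poincar\'e recurrence gives $\mu(E_0)=0$, hence $\mu(E)=0$. The case of two limits $-\infty$ is symmetric, and the claim follows.

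Consequently, $\varphi$-almost every orbit meets $\Sigma_{C'}$ and spends a time at least one in $\Sigma_{2C'}$. Thus $\Phi\le\mu_\zeta(\Sigma_{2C'})<\infty$.
\end{proof}

\subsection{End of the proof}

It remains to remove the factor $\frac12|V|^2$ from \eqref{flux}. Let $F=e^{b-b'}$. Along the flow $\phi_t$ of $-\nabla b$, we have
$$\frac d{dt}F(\phi_tx)=-\big(\tfrac12|V|^2F\big)(\phi_tx),\qquad\int F(\phi_tx)\,d\nu(b')=e^{b(x)-t}.$$
So $F(\phi_tx)$ decreases to $0$ as $t\to\infty$, for almost every $(x,b,b')$. For these triples,
$$F(x)=\int_0^\infty\big(\tfrac12|V|^2F\big)(\phi_tx)\,dt.$$
Multiply by $f(b(x))e^{-2b(x)}$, integrate in $x$, and substitute $y=\phi_tx$. Since $b(x)=b(y)+t$ and $dx=e^t\,dy$, formula \eqref{flux} yields
$$\int_{\M}f(b)\,e^{-b-b'}dx=\int_0^\infty e^{-t}\int_{\M}f(b+t)\,\tfrac12|V|^2\,d\mu_\zeta\,dt=\Phi\int_\R f.$$
This also shows that $\Phi>0$, and Proposition \ref{mass} is proved.

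\section{Proof of Proposition \ref{hyp}}

For $b\in\B$, let $\PP(b)$ be the set of functions $\beta=b+b'+c$, with $b'\in\B$ and $c\in\R$, such that
\begin{equation}\label{norm}
\int_{\M}f(b)\,e^{-\beta}dx=\int_\R f\quad\text{for all Borel }f\ge0.
\end{equation}
By Proposition \ref{mass}, $\beta_{b,b'}=b+b'+\ln\Phi(b,b')$ belongs to $\PP(b)$ for almost every $(b,b')$. Condition \eqref{norm} determines $c$, so $\beta_{gb,gb'}(gx)=\beta_{b,b'}(x)$. Each $\beta\in\PP(b)$ is $2$-Lipschitz. It is nonincreasing along $\phi_t$, since $\langle\nabla\beta,\nabla b\rangle\ge0$.

\subsection{Uniform estimates}

\begin{lem}\label{est}
There are a constant $C_1$ and a function $a\mapsto R(a)\ge1$ such that, for all $b\in\B$ and $\beta,\beta'\in\PP(b)$:
\begin{enumerate}
\item[(i)] $\beta\ge-C_1$;
\item[(ii)] a connected set on which $b$ is constant and $\beta\le a$ has diameter at most $R(a)$;
\item[(iii)] $\int_{\M}e^{-(\beta+\beta')/2}\,|\nabla(\beta-\beta')|^2\,dx\le16$.
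\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega>0$ be a lower bound for the volumes of unit balls. The ball $B(x,1)$ has $e^{-\beta}dx$-measure at least $\omega e^{-\beta(x)-2}$. It lies in $\{|b-b(x)|\le1\}$, which has measure $2$ by \eqref{norm}. This gives (i).

A set as in (ii), of diameter larger than $2j$, contains $j+1$ points at mutual distances at least $2$. The same argument gives $(j+1)\,\omega e^{-a-2}\le2$, whence (ii).

For (iii), let $k=e^{-b}$ and $\psi=e^{b-(\beta+\beta')/2}$. Up to a constant, $-\ln\psi$ is the average of two elements of $\B$. It follows that $|\nabla\psi|\le\psi$ and $\D\psi=-\frac14|\nabla(\beta-\beta')|^2\psi$. The field $J=\psi\nabla k-k\nabla\psi$ therefore satisfies
$$\Div J=\tfrac14e^{-(\beta+\beta')/2}|\nabla(\beta-\beta')|^2,\qquad|J|\le e^{-\beta}+e^{-\beta'}.$$
Let $\chi\in C_c^1(\R)$ be a nonnegative bump function, equal to $1$ on a given interval, with $\int|\chi'|=2$. By \eqref{norm}, the field $\chi(b)J$ and its divergence are integrable. Since $\M$ is complete, this divergence has integral zero. Hence
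$$\int\chi(b)\Div J\,dx\le\int|\chi'(b)|\,(e^{-\beta}+e^{-\beta'})\,dx=4.$$
We conclude by letting the interval exhaust $\R$.
\end{proof}

\begin{lem}\label{everywhere}
There are $b\in\B$ and a constant $C_2$ such that, for every $x\in\M$, some $\beta\in\PP(b)$ satisfies $\beta(x)\le C_2$.
\end{lem}

\begin{proof}
For almost every $b$ and all $x$, put
$$F(x,b)=\int e^{-\beta_{b,b'}(x)}\,d\nu_x(b')=e^{-b(x)}\int\Phi(b,b')^{-1}e^{-2b'(x)}\,d\nu(b').$$
This function is $G$-invariant and positive. By Lemma \ref{est}(i), it is bounded, and so are its derivatives in $x$. The functions $e^{-2b'}$ and $e^b$ both solve $\D f=2f$. Hence so does $e^bF$, and
$$\D F+2\langle\nabla b,\nabla F\rangle=0.$$
We now argue as in Garnett's Liouville theorem \cite{Ga}, applying \eqref{green} to $m$, for which $\nabla\ln k=-\nabla b$. The choice $W=F^2\nabla b$ gives $\int F\langle\nabla F,\nabla b\rangle\,dm=0$. The choice $W=F\nabla F$ then gives
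$$\int|\nabla F|^2\,dm=3\int F\langle\nabla F,\nabla b\rangle\,dm=0.$$
So, for almost every $b$, the function $F(\cdot,b)$ is a positive constant $e^{-C_2}$. Each $\nu_x$ is a probability measure, and the lemma follows.
\end{proof}

\subsection{Convergence of the flow lines}

We fix $b$ as in Lemma \ref{everywhere}.

\begin{lem}\label{conv}
There is a constant $R$ with the following property. For each $r>0$ there is $T(r)\ge0$ such that, if $b(x)=b(y)$ and $d(x,y)\le r$, then $d(\phi_tx,\phi_ty)\le R$ for all $t\ge T(r)$.
\end{lem}

\begin{proof}
Project the closed ball of radius $r$ about $x$ to the level set $\{b=b(x)\}$, along the flow lines. The image $K$ is connected and lies within distance $2r$ of $x$. It contains all the points $y$ of the statement. Choose $\beta\in\PP(b)$ with $\beta(x)\le C_2$.

Let $y$ be any point of $K$, and choose $\beta'\in\PP(b)$ with $\beta'(y)\le C_2$. Both functions are at most $a=C_2+8r$ on $K$, hence on $\phi_tK$ for all $t\ge0$. By Lemma \ref{est}(ii), $\phi_tK$ has diameter at most $\rho=R(a)$.

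The open balls $B_j$ of radius $\rho+1$ about the points $\phi_{t_j}x$, where $t_j=2j(\rho+1)$ and $j\ge0$, are pairwise disjoint. On each of them, $\beta$ and $\beta'$ are at most $a+2\rho+2$. By Lemma \ref{est}(iii),
$$\sum_{j\ge0}\int_{B_j}|\nabla(\beta-\beta')|^2\,dx\le16\,e^{a+2\rho+2}.$$
The Hessian of $\beta-\beta'$ is uniformly bounded. So there is $\varepsilon>0$, depending only on $r$, such that if the $j$-th term is at most $\varepsilon$, then $|\nabla(\beta-\beta')|\le1/\rho$ within distance $\rho$ of $\phi_{t_j}x$. This happens for some $t=t_j\le T(r)$, where $T(r)$ depends only on $r$. For this $t$,
$$\beta(\phi_ty)\le\beta'(\phi_ty)+\beta(\phi_tx)-\beta'(\phi_tx)+1\le2C_2+C_1+1.$$
By monotonicity, the bound $\beta(\phi_ty)\le2C_2+C_1+1$ persists for all $t\ge T(r)$. Since $y$ was arbitrary, it holds on the whole connected set $\phi_tK$. Lemma \ref{est}(ii) gives the result, with $R=R(2C_2+C_1+1)$.
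\end{proof}

\subsection{End of the proof}

We use the criterion of Masur, Schleimer and Bowditch \cite[Proposition 3.1]{Bo}, applied to the graph with vertex set $\M$ whose edges join points at distance at most $1$. It says that $\M$ is hyperbolic if there are a constant $D$ and paths $L(x,y)$ from $x$ to $y$ such that:
\begin{itemize}
\item $L(x,y)$ has diameter at most $D$ whenever $d(x,y)\le1$;
\item $L(x,y)$ lies in the $D$-neighbourhood of $L(x,z)\cup L(z,y)$ for all $x,y,z$.
\end{itemize}

Let $\g_x(s)$ be the point where $b=-s$ on the flow line through $x$, and put $s_x=-b(x)$. Let $s(x,y)$ be the least $s\ge\max(s_x,s_y)$ such that $d(\g_x(s'),\g_y(s'))\le R$ for all $s'\ge s$. It exists by Lemma \ref{conv}. Define $L(x,y)$ as the union of $\g_x[s_x,s(x,y)]$, of $\g_y[s_y,s(x,y)]$, and of a segment of length at most $R$ between their ends.

If $d(x,y)\le1$, then $s(x,y)\le\max(s_x,s_y)+T(2)$, which gives the first condition.

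For the second, we may assume by symmetry that $s_1=s(x,z)\ge s(z,y)$. Then $d(\g_x(s_1),\g_y(s_1))\le2R$, so $s(x,y)\le s_1+T(2R)$. Hence $L(x,y)$ lies within distance $T(2R)+R$ of $\g_x[s_x,s_1]\cup\g_y[s_y,s_1]$. The first of these arcs is contained in $L(x,z)$. A point $\g_y(s)$ of the second belongs to $L(z,y)$ if $s\le s(z,y)$. Otherwise it is within distance $R$ of $\g_z(s)\in L(x,z)$. This proves Proposition \ref{hyp}.

\section{Proof of Theorem \ref{harm}}

Let $X$ be a simply connected noncompact harmonic manifold of dimension $n\ge2$. We use the following facts, for which we refer to \cite{Kn} and \cite{KP}. There are no conjugate points in $X$. The volume density $\Theta(r)$ in polar coordinates is the same at all points. Averaging over the spheres about a point commutes with $\D$. The mean curvature $\Theta'/\Theta$ decreases to a limit $\alpha\ge0$, and $X$ is flat if $\alpha=0$ (\cite{RS}, \cite{N}). Finally, Nikolayevsky \cite{N} proved that $\Theta$ is an \emph{exponential polynomial}, that is, a finite linear combination of functions $r^je^{\kappa r}$ with $\kappa\in\mathbb C$.

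His argument shows that the translates of $\Theta$ span a space of finite dimension. This fact appears below as the leading term of an asymptotic expansion. The following term gives a new constraint.

\begin{prop}\label{nolog}
If $E$ is a primitive of $(\Theta'/\Theta)^2$ on $(0,\infty)$, then $\Theta^3E$ is an exponential polynomial.
\end{prop}

\begin{proof}
Put $I=\frac12\Theta'/\Theta+\frac14E$, so that $I'=(\sqrt\Theta)''/\sqrt\Theta$. It suffices to show that $\Theta^3I$ is an exponential polynomial.

The substitution $y=\sqrt\Theta\,f$ turns the radial equation $f''+(\Theta'/\Theta)f'=s^2f$ into $y''=(s^2+I')y$. By the Liouville--Green expansion \cite[Chapter 10]{Ol}, the radial equation has solutions $f_s$ on $(0,\infty)$ such that, as $s\to+\infty$ and uniformly for $r\in[1,6]$,
\begin{equation}\label{wkb}
f_s(r)=e^{-sr}\,\Theta(r)^{-1/2}\Big(1-\frac{I(r)}{2s}+O(s^{-2})\Big).
\end{equation}

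Fix a unit speed geodesic $\g$. For $t,u\in[1,2]$, let $x=\g(-t)$, and let $S_u$ be the sphere of radius $u$ about $z=\g(u)$. The function $f_s(d(x,\cdot))$ solves $\D F=s^2F$ on a neighbourhood of the ball bounded by $S_u$. Its spherical means about $z$ form a solution of the radial equation which is regular at $0$, with value $f_s(t+u)$ there. Such a solution is unique, so
\begin{equation}\label{mean}
\int_{S_u}f_s(d(x,y))\,dy=\Psi(s,u)\,f_s(t+u),
\end{equation}
where $dy$ is the area measure and $\Psi(s,u)$ does not depend on $t$.

We evaluate the left side by Laplace's method. On $S_u$, the function $d(x,\cdot)$ takes its values in $[t,6]$ and attains the value $t$ only at $\g(0)$. Its Hessian at that point is the sum of the Hessians of $d(x,\cdot)$ and $d(z,\cdot)$, restricted to $\dot\g(0)^\perp$. It is nondegenerate, because $x$ and $z$ are not conjugate. For each $u$, choose a local parametrization $\eta\mapsto y_u(\eta)$ of $S_u$ with $y_u(0)=\g(0)$, whose area density $j_u$ satisfies $j_u(0)=1$. Put
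$$\varphi(\eta)=d(\g(-t),y_u(\eta))-t,\qquad a(\eta)=j_u(\eta)\Big(\frac{\Theta(t)}{\Theta(t+\varphi(\eta))}\Big)^{1/2},$$
and let $D>0$ be the determinant of the Hessian of $\varphi$ at $0$.

Let $\mathcal A$ be the algebra of functions on $[1,2]^2$ which are finite sums $\sum_i a_i(t)c_i(u)$. In a fixed chart about $\g(0)$, the jet of $d(\g(-t),\cdot)$ depends only on $t$, and the jet of $y_u$ depends only on $u$. By the chain rule, all Taylor coefficients of $\varphi$ and $a$ at $0$ belong to $\mathcal A$. In particular $D\in\mathcal A$.

In Laplace's expansion of $\int e^{-s\varphi}a\,d\eta$, the first correction is a universal polynomial in these Taylor coefficients and in the entries of the inverse Hessian. Its degree in the latter is at most three. It is therefore of the form $P/D^3$ with $P\in\mathcal A$. By \eqref{wkb}, the left side of \eqref{mean} equals
$$e^{-st}\Big(\frac{2\pi}s\Big)^{\frac{n-1}2}\big(\Theta(t)D\big)^{-1/2}\Big(1+\frac1s\Big(\frac P{D^3}-\frac{I(t)}2\Big)+O(s^{-2})\Big).$$
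Dividing by $f_s(t+u)$, we obtain
$$e^{-su}\Big(\frac s{2\pi}\Big)^{\frac{n-1}2}\Psi(s,u)=\Big(\frac{\Theta(t+u)}{\Theta(t)D}\Big)^{1/2}\Big(1+\frac1s\Big(\frac P{D^3}+\frac{I(t+u)-I(t)}2\Big)+O(s^{-2})\Big).$$
The left side does not depend on $t$, so neither do the two coefficients on the right. Thus there are functions $c_1,c_2$ of $u$ such that
$$\Theta(t+u)=c_1(u)\,\Theta(t)\,D,\qquad I(t+u)=I(t)+c_2(u)-\frac{2P}{D^3}.$$
It follows that $(t,u)\mapsto(\Theta^3I)(t+u)$ belongs to $\mathcal A$.

The functions $t\mapsto(\Theta^3I)(t+u)$ on $[1,2]$ therefore lie in a space of finite dimension, and so do all their derivatives in $u$. Hence $\Theta^3I$ satisfies a nontrivial linear differential equation with constant coefficients on some interval. Being analytic, it satisfies this equation on all of $(0,\infty)$, and it is an exponential polynomial.
\end{proof}

We now assume that $X$ is not flat, so that $\alpha>0$. Every nonzero real exponential polynomial $F$ satisfies, as $r\to\infty$,
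\begin{equation}\label{lead}
e^{-\kappa r}F=r^j\big(A(r)+O(1/r)\big),\qquad(e^{-\kappa r}F)'=r^j\big(A'(r)+O(1/r)\big).
\end{equation}
Here $\kappa\in\R$, $j\ge0$ is an integer, and $A\ne0$ is a finite linear combination of functions $e^{i\omega r}$, $\omega\in\R$. In particular, $0<\limsup|A|<\infty$.

Apply this to $F=\Theta$, for which $\kappa=\alpha$. The function $e^{-\alpha r}\Theta$ is nondecreasing, so $\liminf A'\ge0$. Since $A'$ is almost periodic with mean zero, it vanishes, and $A$ is a constant $c>0$. Then $q=\Theta'/\Theta-\alpha$ is $O(1/r)$, and
$$E-\alpha^2r=2\alpha\ln(e^{-\alpha r}\Theta)+\int_1^rq^2+\text{const}=2\alpha j\ln r+O(1).$$
By Proposition \ref{nolog}, $\Theta^3(E-\alpha^2r)$ is an exponential polynomial. If $j>0$, it is asymptotic to $2\alpha jc^3\,e^{3\alpha r}r^{3j}\ln r$, which is incompatible with \eqref{lead}. Therefore $j=0$ and $\Theta(r)\sim ce^{\alpha r}$. In other words, the volume growth is purely exponential.

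Knieper \cite{Kn} proved that a harmonic manifold with purely exponential volume growth is Gromov hyperbolic and has Anosov geodesic flow, and that it is a rank one symmetric space if it has a compact quotient. This settles the case of closed harmonic manifolds with infinite fundamental group. The remaining case is Szab\'o's theorem \cite{Sz}, and Theorem \ref{harm} is proved.

\small
\begin{thebibliography}{BCG}

\bibitem[{\bf A}]{A} A. Ancona, Th\'eorie du potentiel sur les graphes et les vari\'et\'es, in {\em \'Ecole d'\'et\'e de Probabilit\'es de Saint-Flour XVIII}, Lecture Notes in Math. {\bf 1427} (1990), 1--112.

\bibitem[{\bf BCG}]{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, {\em Geom. Funct. Anal.} {\bf 5} (1995), 731--799.

\bibitem[{\bf BFL}]{BFL} Y. Benoist, P. Foulon and F. Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, {\em J. Amer. Math. Soc.} {\bf 5} (1992), 33--74.

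\bibitem[{\bf BM}]{BM} M. Bestvina and G. Mess, The boundary of negatively curved groups, {\em J. Amer. Math. Soc.} {\bf 4} (1991), 469--481.

\bibitem[{\bf Bo}]{Bo} B. H. Bowditch, Uniform hyperbolicity of the curve graphs, {\em Pacific J. Math.} {\bf 269} (2014), 269--280.

\bibitem[{\bf Br}]{Br} R. Brooks, The fundamental group and the spectrum of the Laplacian, {\em Comment. Math. Helv.} {\bf 56} (1981), 581--598.

\bibitem[{\bf DR}]{DR} E. Damek and F. Ricci, A class of nonsymmetric harmonic Riemannian spaces, {\em Bull. Amer. Math. Soc.} {\bf 27} (1992), 139--142.

\bibitem[{\bf FL}]{FL} P. Foulon and F. Labourie, Sur les vari\'et\'es compactes asymptotiquement harmoniques, {\em Invent. Math.} {\bf 109} (1992), 97--111.

\bibitem[{\bf Ga}]{Ga} L. Garnett, Foliations, the ergodic theorem and Brownian motion, {\em J. Funct. Anal.} {\bf 51} (1983), 285--311.

\bibitem[{\bf Gu}]{Gu} Y. Guivarc'h, Sur la loi des grands nombres et le rayon spectral d'une marche al\'eatoire, {\em Ast\'erisque} {\bf 74} (1980), 47--98.

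\bibitem[{\bf K1}]{K1} V. A. Kaimanovich, Brownian motion and harmonic functions on covering manifolds. An entropic approach, {\em Soviet Math. Dokl.} {\bf 33} (1986), 812--816.

\bibitem[{\bf K2}]{K2} V. A. Kaimanovich, Discretization of bounded harmonic functions on Riemannian manifolds and entropy, in {\em Potential Theory (Nagoya, 1990)}, de Gruyter (1992), 213--223.

\bibitem[{\bf Kn}]{Kn} G. Knieper, New results on noncompact harmonic manifolds, {\em Comment. Math. Helv.} {\bf 87} (2012), 669--703.

\bibitem[{\bf KP}]{KP} G. Knieper and N. Peyerimhoff, Noncompact harmonic manifolds, arXiv:1302.3841.

\bibitem[{\bf L1}]{L1} F. Ledrappier, Harmonic measures and Bowen--Margulis measures, {\em Israel J. Math.} {\bf 71} (1990), 275--287.

\bibitem[{\bf L2}]{L2} F. Ledrappier, Linear drift and entropy for regular covers, {\em Geom. Funct. Anal.} {\bf 20} (2010), 710--725.

\bibitem[{\bf L3}]{L3} F. Ledrappier, Volume entropy rigidity of non-positively curved symmetric spaces, arXiv:1110.0414.

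\bibitem[{\bf LS}]{LS} T. Lyons and D. Sullivan, Function theory, random paths and covering spaces, {\em J. Differential Geom.} {\bf 19} (1984), 299--323.

\bibitem[{\bf LSh}]{LSh} F. Ledrappier and L. Shu, Entropy rigidity of symmetric spaces without focal points, {\em Trans. Amer. Math. Soc.} {\bf 366} (2014), 3805--3820.

\bibitem[{\bf LW}]{LW} F. Ledrappier and X. Wang, An integral formula for the volume entropy with applications to rigidity, {\em J. Differential Geom.} {\bf 85} (2010), 461--477.

\bibitem[{\bf MT}]{MT} J. Maher and G. Tiozzo, Random walks on weakly hyperbolic groups, {\em J. Reine Angew. Math.} {\bf 742} (2018), 187--239.

\bibitem[{\bf N}]{N} Y. Nikolayevsky, Two theorems on harmonic manifolds, {\em Comment. Math. Helv.} {\bf 80} (2005), 29--50.

\bibitem[{\bf Ol}]{Ol} F. W. J. Olver, {\em Asymptotics and Special Functions}, Academic Press (1974).

\bibitem[{\bf Os}]{Os} D. Osin, Acylindrically hyperbolic groups, {\em Trans. Amer. Math. Soc.} {\bf 368} (2016), 851--888.

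\bibitem[{\bf RS}]{RS} A. Ranjan and H. Shah, Harmonic manifolds with minimal horospheres, {\em J. Geom. Anal.} {\bf 12} (2002), 683--694.

\bibitem[{\bf Su}]{Su} D. Sullivan, Related aspects of positivity in Riemannian geometry, {\em J. Differential Geom.} {\bf 25} (1987), 327--351.

\bibitem[{\bf Sz}]{Sz} Z. I. Szab\'o, The Lichnerowicz conjecture on harmonic manifolds, {\em J. Differential Geom.} {\bf 31} (1990), 1--28.

\bibitem[{\bf Z}]{Z} A. M. Zimmer, Compact asymptotically harmonic manifolds, {\em J. Mod. Dyn.} {\bf 6} (2012), 377--403; arXiv:1205.2271.

\end{thebibliography}
\end{document}
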